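\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\mE}{\mathcal E}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mW}{\mathcal W}
\newcommand{\tL}{\tilde L}
\newcommand{\Nreg}{N_{\mathrm{reg}}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{On the number of lines on non-ruled surfaces}
\author{Claude}
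\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex surface of degree $d$ in $\PP^3$ without ruled components contains at most $\frac{25}{3}d^2-15d$ lines, whatever its singularities. In particular, the leading coefficient $11$ of Salmon's classical bound is not optimal.
\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with the number $N$ of lines on a reduced surface $X\subset\PP^3_\CC$ of degree $d$. We call an irreducible surface \emph{ruled} if it is covered by lines. If $X$ has no ruled component, then all its lines are contained in the flecnodal curve, which is cut out on $X$ by a form of degree $11d-24$. This argument goes back to Salmon and Clebsch (see \cite[Thm.~13, Cor.~21]{Kollar}) and gives
\begin{equation}\label{eq:salmon}
N\le 11d^2-24d .
\end{equation}
The bound \eqref{eq:salmon} is a standard tool in incidence geometry \cite{GK,Kollar}, where one has no control over the singularities of $X$. The Fermat surface contains $3d^2$ lines, and in a few degrees there are better examples \cite{BS,YZ}. The maximum is $64$ for $d=4$ \cite{Segre,RS64,GR}, and it is unknown for every $d\ge5$ (cf.\ \cite[Rem.~16]{Kollar}).

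For \emph{smooth} surfaces, Segre \cite{Segre} stated the bound $(d-2)(11d-6)$. Bauer and Rams \cite{BR} justified his approach and obtained $11d^2-30d+18$, whereas smooth quintics contain at most $127$ lines by \cite{RS5}. To our knowledge, it has remained open whether the leading coefficient $11$ can be lowered at all, even in the smooth case. We answer this question with no assumption on the singularities.

\begin{theo}\label{thm}
Let $X\subset\PP^3_\CC$ be a reduced surface of degree $d$ without ruled components. Then the number $N$ of lines on $X$ satisfies
\[
N\le \tfrac{25}{3}\,d^2-15\,d .
\]
\end{theo}

Theorem~\ref{thm} improves on \eqref{eq:salmon} for all $d\ge4$, and on the known bounds for smooth surfaces for all $d\ge 6$:
\[
\begin{array}{r|cccccc}
d & 6&7&8&10&12&20\\ \hline
\eqref{eq:salmon} & 252&371&512&860&1296&3920\\
\text{\cite{BR}, $X$ smooth} &234&347&482&818&1242&3818\\
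\text{Theorem~\ref{thm}} &210&303&413&683&1020&3033
\end{array}
\]
We do not expect it to be sharp, and the exact maximum remains open.

\medskip

The proof compares two estimates for the number of intersections among the lines. The upper estimate extends Segre's observation that a line is met by at most $8d-14$ others unless it is of the second kind (Sect.~\ref{s:kind}). The lower estimate is the new ingredient. Along each line, the square of its direction spans a subbundle of the rank $6$ bundle $\Sym^2T_{\PP^3}$, and these subbundles define a parabolic structure on a resolution of $X$. We show that it is semistable once $X$ carries about $8d^2$ lines (Sect.~\ref{s:sub}). Bogomolov's inequality then forces an average line to meet at least about $\frac{8N}{5d}-5d$ others (Sect.~\ref{s:ineq}). The comparison leads to the coefficient $\frac{65}{8}$. Taking into account the lines of the second kind and the lines in $\sing(X)$, we arrive at $\frac{25}{3}$ in Sect.~\ref{s:proof}.

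Chern class inequalities with fractional weights were applied to the counting of lines by Miyaoka \cite{Miyaoka}. He works with the logarithmic cotangent bundle of the surface, which by itself gives no bound for surfaces in $\PP^3$ (see \cite[Rem.~3]{Miyaoka}). A parabolic structure on the pull-back of $T_{\PP^2}$, attached to an arrangement of lines in the plane, was used by Panov \cite{Panov}.

\medskip

{\em Conventions:} We work over $\CC$. The bound of Theorem~\ref{thm} is superadditive in $d$, so from now on $X=V(f)$ is irreducible and not ruled. In particular $d\ge3$. A line $L\subset X$ is called \emph{regular} if $L\not\subset\sing(X)$, and $\Nreg$ denotes the number of regular lines.

\section{The flecnodal divisor}\label{s:flec}

For $P,V\in\CC^4$ we write $f(P+sV)=\sum_j s^jf_j(P;V)$. If $f(P)=0$, then $f_j(P;\cdot)$ is a form of degree $j$ on $\CC^4/\CC P$, well defined modulo $f_1,\dots,f_{j-1}$. The resultant of the ternary forms $f_1,f_2,f_3$ has degrees $6,3,2$ in their coefficients and defines a section
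\[
\Phi\in H^0(X,\OO_X(11d-24)).
\]
It vanishes along every line on $X$. Since $X$ is not ruled, we have $\Phi\ne0$ by the Monge--Salmon--Cayley theorem \cite[Thm.~13 and \S~8]{Kollar}. Let $\mu(L)\ge1$ be the multiplicity of a line $L\subset X$ in the cycle of zeroes of $\Phi$. Then
\begin{equation}\label{eq:budget}
\sum_{L\subset X}\mu(L)\le d(11d-24).
\end{equation}

In affine coordinates $x,y,z$, the section $\Phi=\Phi(f)$ is the resultant of the first three Taylor forms of $f$. This makes sense for any holomorphic function $g$, and one has $\Phi(hg)=h^{11}\Phi(g)$ on $V(g)$.

\begin{lemm}\label{lem:24}
If $L\subset\sing(X)$ is a line, then $\mu(L)\ge24$.
\end{lemm}

\begin{proof}
Let $L=V(y,z)$, so that $f\in(y,z)^2$. For general $t$, the number $\mu(L)$ is the intersection multiplicity of $f$ and $\Phi(f)$ at the origin of the plane $x=t$. By upper semicontinuity it suffices to bound this multiplicity from below with $f$ replaced by $f+cyz$, for small $c\ne0$. The quadratic part of $f+cyz$ in $y,z$ is non-degenerate at $x=t$. Hence near $(t,0,0)$ we have $f+cyz=g_1g_2$, where the $V(g_i)$ are smooth analytic surfaces that contain $L$. On $V(g_1)$ one has $\Phi(g_1g_2)=g_2^{11}\Phi(g_1)$, and both $g_2$ and $\Phi(g_1)$ vanish along $L$. Thus $V(g_1)$ contributes at least $12$, and so does $V(g_2)$.
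\end{proof}

Let $\nu:S\to X$ be the minimal resolution of the normalisation of $X$, and let $H$ be the pull-back of the hyperplane class. It is nef, with $H^2=d$. The strict transform $\tL\subset S$ of a regular line $L$ is mapped isomorphically onto $L$.

By adjunction $K_S=(d-4)H-\Delta$, where $\nu(\Delta)\subset\sing(X)$. The non-exceptional part of $\Delta$ is the conductor, so it is effective. As $K_S$ is non-negative on exceptional curves, the negativity lemma gives $\Delta\ge0$. Therefore
\begin{equation}\label{eq:adj}
K_S\cdot H\le d(d-4)\qquad\text{and}\qquad -\tL^2=K_S\cdot\tL+2\le d-2 .
\end{equation}

For $p\in S$ let $m_p$ be the number of curves $\tL$ through $p$. We call $p$ a \emph{crossing} if $m_p\ge2$. At a crossing the image of $d\nu$ contains the directions of two distinct lines, so $\nu$ is an immersion at $p$. Hence the $m_p$ curves are pairwise transversal and the corresponding lines lie in one plane. In particular $m_p\le d$.

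\section{Lines of the first and of the second kind}\label{s:kind}

For a regular line $L$ we put
\[
v(L):=\sum_{p\in\tL}\min(m_p-1,\,2).
\]
The aim of this section is the following estimate.

\begin{prop}\label{prop:val}
Let $L$ be a regular line.
\begin{itemize}
\item[(a)] If $\mu(L)=1$, then $v(L)\le 8d-14$.
\item[(b)] If $\mu(L)=2$, then $v(L)\le 9d-16$.
\end{itemize}
\end{prop}

For smooth $X$, part (a) is due to Segre \cite[pp.~88--90]{Segre}, see also \cite[Prop.~2.1]{BR}. We use the family of second principal tangents along $L$, which was studied for quartics in \cite[\S~6]{Segre} and \cite[\S~2]{RS2}.

Choose affine coordinates such that $L=V(y,z)$ and the point at infinity of $L$ is general. Write $f=\alpha(x)y+\beta(x)z+\dots$, where the dots stand for terms of higher order in $y,z$, and put
\[
G(t;u,s):=f\bigl(t+u,\ \beta(t)s,\ -\alpha(t)s\bigr)=\sum_{i\ge0,\,j\ge1}G_{ij}(t)\,u^is^j .
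\]
If $(t,0,0)$ is a smooth point of $X$, then $G(t;\cdot,\cdot)$ is the restriction of $f$ to the tangent plane at that point. We have $G_{01}=0$ and
\[
W:=G_{11}=\alpha'\beta-\alpha\beta',\qquad G_{21}=\tfrac12W',\qquad G_{31}=\tfrac16(\alpha'''\beta-\alpha\beta''').
\]
With $B:=G_{02}$, the quadratic part of $G$ is $s(Wu+Bs)$. Note that $\deg B\le3d-4$.

The polynomial $W$ is zero iff the tangent plane of $X$ is constant along $L$. Otherwise $\deg W=2d-4$, because $W$ is, up to a constant, the dehomogenised Jacobian of two binary forms of degree $d-1$, and the point at infinity is general. In that case we put $\rho:=B/W$ and define rational functions $a_k(t)$ by
\[
G(t;-\rho s,s)=\sum_{k\ge3}a_k(t)s^k .
\]
Explicitly,
\begin{align}
W^2a_3&=\tfrac12W'B^2-G_{12}BW+G_{03}W^2, \label{eq:a3}\\
W^2a_4&=-G_{31}B^3/W+G_{22}B^2-G_{13}BW+G_{04}W^2. \label{eq:a4}
\end{align}

\begin{Definition}
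The regular line $L$ is \emph{of the second kind} if $W\not\equiv0$ and $a_3\equiv0$. Otherwise it is \emph{of the first kind}.
\end{Definition}

For smooth $X$ this agrees with Segre's notion.

\begin{lemm}\label{lem:mult}
If $L$ is of the second kind, then $\mu(L)\ge2$. If moreover $a_4\equiv0$, then $\mu(L)\ge3$.
\end{lemm}

\begin{proof}
Near a general point of $L$ the surface $X$ is smooth and $f_2$ is non-degenerate on its tangent planes. Let $e$ and $v$ be local vector fields that span the two null directions of $f_2$, with $e$ tangent to $L$. Then $\Phi$ equals $f_3(e)f_3(v)$ up to a unit, and $f_3(e)$ vanishes along $L$. The restriction of $f_k(v)$ to $L$ equals $a_k$ up to a unit, which gives the first claim.

Put $\dot v:=\partial_vv$. Writing $f_j$ also for the associated multilinear form, we have
\[
\partial_v\bigl(f_j(v)\bigr)=(j+1)f_{j+1}(v)+j\,f_j(v,\dots,v,\dot v).
\]
For $j=1$ this shows that $\dot v$ is tangent to $X$, say $\dot v=c_1e+c_2v$. For $j=2$ it shows that $c_1$ is a multiple of $f_3(v)$. For $j=3$ we obtain $\partial_v(f_3(v))\equiv4f_4(v)$ modulo $f_3(v)$. As $v$ is transversal to $L$, the function $f_3(v)$ vanishes doubly along $L$ when $a_3\equiv a_4\equiv0$.
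\end{proof}

\begin{lemm}\label{lem:div}
If $L$ is of the second kind, then $W$ divides $B^2$.
\end{lemm}

\begin{proof}
Fix $t_0\in\CC$, let $\OO$ be the local ring at $t_0$, and let $h\in\{\alpha,\beta\}$ have the least order at $t_0$. The vector $(\beta',-\alpha')-\frac{h'}{h}(\beta,-\alpha)$ equals $W/h$ times a constant vector. Since $B$ is a quadratic form in $(\beta,-\alpha)$ with polynomial coefficients, the chain rule yields
\begin{equation}\label{eq:chain}
B'-G_{12}-2\,\frac{h'}{h}\,B\ \in\ W\OO .
\end{equation}
Suppose that $\ord W>2\ord B$ at $t_0$. We insert \eqref{eq:chain} into the right-hand side of \eqref{eq:a3}, which is zero, and divide by $WB^2$ to get
\[
\frac{W'}{2W}-\frac{B'}{B}+2\,\frac{h'}{h}\ \in\ \frac{W}{B^2}\,\OO\ \subset\ \OO .
\]
But the left-hand side has the residue $\frac12\ord W-\ord B+2\ord h>0$, contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:val}]
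Suppose first that $W\equiv0$. By continuity, every line whose strict transform meets $\tL$ lies in the constant tangent plane along $L$. Thus $v(L)\le d-1\le 8d-14$.

Let $W\not\equiv0$, and let $k$ be minimal with $a_k\not\equiv0$. By Lemma~\ref{lem:mult} we have $k=3$ in case (a) and $k\in\{3,4\}$ in case (b). By \eqref{eq:a3}, \eqref{eq:a4} and Lemma~\ref{lem:div}, the function $\Xi:=W^2a_k$ is a non-zero polynomial.

To bound its degree, note that $a_k=f_k(P;V)$ for $P=(1,t,0,0)$ and $V=(0,-\rho,\beta,-\alpha)$. As $a_k$ is the first non-zero coefficient of $f(P+sV)$, it does not change if we replace $V$ by
\[
V+(\rho/t)P=(\rho/t,\,0,\,\beta,\,-\alpha).
\]
The latter vector is $O(t^{d-1})$ for $t\to\infty$. Hence
\[
\deg\Xi\le(4d-8)+(d-k)+k(d-1),
\]
which is $8d-14$ for $k=3$ and $9d-16$ for $k=4$.

It remains to show that $\ord_{t_0}\Xi\ge\min(m_p-1,2)$ for every crossing $p\in\tL$, where $\nu(p)=(t_0,0,0)$. If $\nu(p)\in\sing(X)$, then $\alpha,\beta$, and thus $W,B$, vanish at $t_0$. Otherwise $G(t_0;u,s)$ is divisible by $m_p$ distinct linear forms, one of which is $s$. So there are two possibilities:
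\begin{itemize}
\item[(i)] $W(t_0)\ne0$, $m_p=2$, and the second line is $u=-\rho(t_0)s$;
\item[(ii)] $W(t_0)=B(t_0)=0$.
\end{itemize}
In case (i) all $a_j$ vanish at $t_0$, and we are done. In case (ii) every term of \eqref{eq:a3} and \eqref{eq:a4} has order at least two, except possibly $G_{31}\cdot B\cdot(B^2/W)$, whose order is at least one. If that order is one, then $G_{31}(t_0)\ne0$, $\ord B=1$ and $\ord W=2$. In particular $\nu(p)$ is a smooth point of $X$, we have $G_{21}(t_0)=0$, and $G_{12}(t_0)\ne0$ by \eqref{eq:chain}. The lowest part of $G(t_0;u,s)$ is then $s^2(G_{12}u+G_{03}s)$. It has only two distinct factors, so $m_p=2$ and order one suffices.
\end{proof}

\section{Technical preliminaries}\label{s:prel}

Let $Y$ be a smooth projective surface with a nef and big divisor $H$. Degrees $\deg=c_1\cdot H$ and slope semistability of sheaves on $Y$ always refer to $H$. We use the following facts, see \cite[\S\S~2, 4, 5]{GKP}:
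\begin{itemize}
\item an unstable torsion-free sheaf has a unique maximal destabilising subsheaf;
\item tensor products, and hence symmetric powers, of semistable bundles are semistable;
\item a semistable bundle $\mW$ satisfies Bogomolov's inequality $2\ch_2(\mW)\le c_1(\mW)^2/\rk\mW$.
\end{itemize}

We need the parabolic version of the last fact. Let $\mE$ be a vector bundle on $Y$ and let $\sum C_i$ be a divisor with simple normal crossings. Suppose that each $\mE|_{C_i}$ is filtered by subbundles, with graded pieces $\gr_i^a$ labelled by rational \emph{weights} $a\in[0,1)$, smaller subbundles having larger weights. A saturated subsheaf $\mG\subset\mE$ inherits a filtration at the generic point of each $C_i$, and we put
\[
\pdeg\mG:=\deg\mG+\sum_{i,a}a\,\rk\gr_i^a(\mG)\;C_i\cdot H .
\]
At a node $q\in C_i\cap C_j$ choose a basis $(e_l)$ of the fiber $\mE_q$ that is adapted to both filtrations. Let $a_i(e_l)$ and $a_j(e_l)$ be the two weights of $e_l$, and put $\sigma_q:=\sum_l a_i(e_l)a_j(e_l)$.

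The next lemma is well known (see \cite{Biswas,Mochizuki,Panov}). We recall the argument because $H$ is not assumed to be ample.

\begin{lemm}\label{lem:BG}
Assume that $\pdeg\mG/\rk\mG\le\pdeg\mE/\rk\mE$ for every saturated subsheaf $0\ne\mG\subset\mE$. Then
\begin{multline}\label{eq:BG}
2\ch_2(\mE)+\sum_{i,a}\Bigl(2a\deg_{C_i}(\gr_i^a)+a^2\rk(\gr_i^a)\,C_i^2\Bigr)+2\sum_q\sigma_q\\
\le\frac1{\rk\mE}\Bigl(c_1(\mE)+\sum_{i,a}a\rk(\gr_i^a)\,C_i\Bigr)^2 .
\end{multline}
\end{lemm}

\begin{proof}
Let $m$ be a sufficiently divisible common denominator of the weights. By Kawamata's covering trick \cite[Thm.~1-1-1]{KMM} there is a finite Galois cover $\pi:Z\to Y$, with $Z$ smooth, such that each $\pi^*C_i$ is $m$ times a divisor, given locally by $t_i=0$. For a local frame $(e_l)$ of $\mE$ adapted to the filtrations, consider the sections $\prod_it_i^{-ma_i(e_l)}\cdot\pi^*e_l$. As the weights lie in $[0,1)$, the module they span does not depend on the frame. We obtain a Galois-equivariant bundle $\mW\supset\pi^*\mE$. By the standard formulae for parabolic Chern classes \cite[Ch.~3]{Mochizuki}, the two sides of \eqref{eq:BG}, multiplied by $\deg\pi$, are $2\ch_2(\mW)$ and $c_1(\mW)^2/\rk\mW$.

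Suppose that $\mW$ is unstable with respect to $\pi^*H$. Its maximal destabilising subsheaf is Galois-invariant, so it is the saturation of $\pi^*\mG$ for a saturated $\mG\subset\mE$. Near a general point of $C_i$ there is an adapted frame, part of which spans $\mG$. Thus the saturation has degree $\deg\pi\cdot\pdeg\mG$, which contradicts the assumption. Bogomolov's inequality for $\mW$ completes the proof.
\end{proof}

\section{Lines and subsheaves}\label{s:sub}

In this section and the next we assume that
\begin{equation}\label{eq:many}
d\ge4\qquad\text{and}\qquad \Nreg\ge8d^2-\tfrac{27}{2}d .
\end{equation}
We will freely remove finitely many points from $S$, so that saturated subsheaves become subbundles. All counts rest on the following consequence of $H$ being nef and $H\cdot\tL=1$: a non-zero section of a line bundle of degree $e$ vanishes along at most $e$ of the curves $\tL$.

We consider the bundles
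\[
Q:=\nu^*T_{\PP^3}(-1)=\OO_S^4/\OO_S(-1),\qquad \mE:=\Sym^2Q,
\]
of degrees $d$ and $4d$. The direction of a regular line $L$ gives a subbundle $\lambda_L\subset Q|_{\tL}$ isomorphic to $\OO_{\PP^1}(1)$, and hence a subbundle $\lambda_L^2\subset\mE|_{\tL}$ isomorphic to $\OO_{\PP^1}(2)$. Let
\[
T:=\ker\bigl(f_1:Q\to\OO_S(d-1)\bigr),\qquad \mK:=\ker\bigl(f_2:\Sym^2T\to\OO_S(d-2)\bigr).
\]
Then $\lambda_L\subset T|_{\tL}$ and $\deg T\ge-d(d-2)$. Developable surfaces are ruled, so the second fundamental form $f_2|_T$ is generically non-degenerate. In particular $\rk\mK=2$.

\begin{lemm}\label{lem:ss}
The bundles $Q$ and $\mE$ are semistable.
\end{lemm}

\begin{proof}
It suffices to treat $Q$. Let $A\subset Q$ have rank one. The linear form that defines a general hyperplane section $C\subset S$ induces a map $Q|_C\to\OO_C$. This map is non-zero on $A|_C$, because a general plane through a point does not contain a given direction. Hence $\deg A\le0$.

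Let $F\subset Q$ be saturated of rank two, and suppose that the line bundle $M:=(Q/F)^{\vee\vee}$ has degree less than $d/3$. It is globally generated outside a finite set, so it is nef. We claim that
\begin{equation}\label{eq:claim}
M\cdot\tL=0\quad\text{for at most } 4d(d-2)\text{ regular lines }L .
\end{equation}

If $F=T$, then the tangent plane of $X$ is constant along such a line. Thus $W\equiv0$, and $f_2|_T$ degenerates along $\tL$. The discriminant of $f_2|_T$ is a non-zero section of $(\det T)^{-2}(2d-4)$, whose degree is at most $4d(d-2)$.

If $F\ne T$, then the non-zero map $T\to M$ induces a non-zero map $A:=\det T\otimes M^{-1}\to T$, and $\deg A>\frac53d-d^2$. If $M\cdot\tL=0$, then $\lambda_L\to M|_{\tL}$ is zero, so $A|_{\tL}$ is mapped into $\lambda_L$. Evaluating $f_2$ on $A$ we get a section of $A^{-2}(d-2)$. If it is zero, then $f_3$ gives a section of $A^{-3}(d-3)$, which is non-zero because $\Phi\ne0$. Either section vanishes along the lines in question, and both line bundles have degree less than $4d(d-2)$. This proves \eqref{eq:claim}.

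Since $M$ is nef and $\nu^*\Phi$ vanishes along all $\tL$, we infer that
\[
\Nreg-4d(d-2)\le M\cdot\sum\tL\le(11d-24)\deg M<\tfrac{11}{3}d^2-8d .
\]
This contradicts \eqref{eq:many}.
\end{proof}

\begin{lemm}\label{lem:K}
For every regular line $L$ one has $\lambda_L^2\subset\mK|_{\tL}$.
\end{lemm}

\begin{proof}
Near a general point of $L$ the surface is a graph $z=\phi(x,y)$, where $\phi=y^kh$, $k\ge1$ and $h(x,0)\not\equiv0$. After subtracting a constant multiple of $y$ from $z$, we can assume that $h(x,0)$ is non-constant if $k=1$. Up to a unit, $f_2|_T$ is $\phi_{xx}dx^2+2\phi_{xy}dx\,dy+\phi_{yy}dy^2$. Along $L$, the coefficient $\phi_{xx}$ vanishes to higher order than $\phi_{xy}$ if $k=1$, and than $\phi_{yy}$ if $k\ge2$. So the form still annihilates $\lambda_L^2$ after the common power of $y$ has been cancelled.
\end{proof}

The next lemma is a version of the inflection divisor of a foliation, cf.\ \cite{Pereira,FP}.

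\begin{lemm}\label{lem:infl}
Let $A\subset T$ be a saturated subsheaf of rank one on which $f_2$ vanishes. Then $A|_{\tL}=\lambda_L$ for at most $d(d-3)+2\deg T-3\deg A$ regular lines $L$.
\end{lemm}

\begin{proof}
The preimage of $A(1)$ under $d\nu:T_S\to T(1)$ is a foliation $\mathcal F\subset T_S$, and $T_S/\mathcal F$ embeds into $(T/A)(1)$. By \eqref{eq:adj},
\[
-\deg\mathcal F=K_S\cdot H+\deg(T_S/\mathcal F)\le d(d-3)+\deg T-\deg A .
\]
Let $\hat A\subset\OO_S^4$ be the preimage of $A$. Differentiating sections of $\hat A$ along $\mathcal F$ gives an $\OO_S$-linear map $\mathcal F\otimes\hat A\to\OO_S^4/\hat A=Q/A$, which is zero on $\mathcal F\otimes\OO_S(-1)$. Its image lies in $T/A$, as one sees by differentiating $f_1|_{\hat A}=0$ and using $f_2|_{\hat A}=0$. We obtain a map
\[
\mathcal F\otimes A\to T/A .
\]
It is non-zero, for otherwise the leaves of $\mathcal F$ would be lines and $X$ would be ruled. If $A|_{\tL}=\lambda_L$, then $\tL$ is a leaf along which $\hat A$ is constant, so the map vanishes along $\tL$. The claim follows by comparing degrees.
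\end{proof}

For a subquotient of $\mE$ it is convenient to use the normalised degree $\deg_0:=\deg-\frac23d\cdot\rk$. We put
\[
U:=d^2-\tfrac43d,\qquad \tau:=\tfrac23d-\deg T,\qquad\text{so that}\quad 0\le\tau\le U .
\]
Let $\mG\subset\mE$ be saturated of rank $r$, where $1\le r\le5$. We write $N(\mG)$ for the number of regular lines with $\lambda_L^2\subset\mG|_{\tL}$. Let $\mG_0:=\mG\cap\mK$, and let $\mG_1$ be the saturation of $\mG/\mG_0$ in $\mE/\mK$. Finally, put
\[
\delta:=-\deg_0\mG,\qquad \delta_0:=-\deg_0\mG_0,\qquad \gamma:=\deg_0\mG_1 .
\]
Lemma~\ref{lem:ss} gives $\delta\ge0$. If $\lambda_L^2$ lies in $\mG|_{\tL}$ but not in $\mG_0|_{\tL}$, then the determinant of $\mG/\mG_0\to\mG_1$ vanishes along $\tL$ by Lemma~\ref{lem:K}. Therefore
\begin{equation}\label{eq:jump}
0\le N(\mG)-N(\mG_0)\le\gamma+\delta-\delta_0 .
\end{equation}

The sheaf $\mE/\mK$ is an extension of $\mE/\Sym^2T\cong Q\otimes(Q/T)$ by $\Sym^2T/\mK$. The former is semistable with $\deg_0/\rk=\tau$. The latter embeds into $\OO_S(d-2)$, so it has $\deg_0\le U-\frac43d$. With $r_1:=\rk\mG_1$ we obtain
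\begin{equation}\label{eq:gamma}
\gamma\le
\begin{cases}
0&\text{if } r_1=0,\\
(r_1-1)\tau+U&\text{if } r_1=1,2,3,\\
3\tau+U-\frac43d&\text{if } r_1=4 .
\end{cases}
\end{equation}

\begin{prop}\label{prop:sub}
Put $n_0:=\frac{15}{2}d^2-\frac{25}{2}d$.
\begin{itemize}
\item[(a)] If $\mK\not\subset\mG$, then $N(\mG)\le\frac r6\,n_0+2\delta$.
\item[(b)] If $\mK\subset\mG$, then $\delta\ge5d\,(1-\frac r6)$.
\end{itemize}
\end{prop}

\begin{proof}
{\sl (a)} Note that $\frac16n_0=\frac54U-\frac5{12}d\ge U$. If $\mG_0=0$, then \eqref{eq:jump} and \eqref{eq:gamma} give $N(\mG)\le rU+\delta$, as required.

Let $\rk\mG_0=1$, so that $r_1=r-1$. The discriminant on $\Sym^2T$ induces a map $\mG_0^{\otimes2}\to(\det T)^{\otimes2}$, which vanishes exactly where $\mG_0$ is spanned by a square. If this map is non-zero, then $N(\mG_0)\le2\delta_0-2\tau$. Since $\delta_0\le\gamma+\delta$, we infer from \eqref{eq:jump} that
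\[
N(\mG)\le b_1+2\delta,\qquad\text{where } b_1:=2\gamma-2\tau .
\]
If the map is zero, then $\mG_0=A^{\otimes2}$ with $A$ as in Lemma~\ref{lem:infl}, and $\deg A=\frac13d-\frac12\delta_0$. That lemma yields $N(\mG_0)\le U-\frac43d-2\tau+\frac32\delta_0$, so \eqref{eq:jump} gives
\[
N(\mG)\le b_2+\tfrac32\delta,\qquad\text{where } b_2:=\tfrac32\gamma-2\tau+U-\tfrac43d .
\]
By \eqref{eq:gamma} and $0\le\tau\le U$ we have the following upper bounds:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
r&1&2&3&4&5\\ \hline
b_1&0&2U&2U&4U&6U-\frac83d\\
b_2&U&\frac52U-\frac43d&\frac52U&\frac72U&5U
\end{array}
\]
Each entry is at most $r(\frac54U-\frac5{12}d)=\frac r6n_0$.

{\sl (b)} Here $\mG_0=\mK$ and $r_1=r-2$. The quotient $M:=\Sym^2T/\mK$ has degree $\frac23d-3\tau+\delta_0$. The projection $\Sym^2T\to M$ is a quadratic form on $T$ that divides $f_2|_T$. Its resultant with the cubic form $f_3|_T$ is therefore a well-defined section of
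\[
M^{3}\otimes(\det T)^{-6}\otimes\OO_S(2d-6).
\]
This section is non-zero because $\Phi\ne0$, and it vanishes along every $\tL$ by Lemma~\ref{lem:K}. Together with \eqref{eq:jump} this gives
\[
\Nreg\le3\delta_0-3\tau+2d^2-8d\le3\delta+3(\gamma-\tau)+2d^2-8d .
\]
If $r=5$, then $\gamma-\tau\le2U$, so $\Nreg\le3\delta+8d^2-16d$. By \eqref{eq:many} we get $\delta\ge\frac56d$. If $2\le r\le4$, then $\gamma-\tau\le U$, so $\Nreg\le3\delta+5d^2-12d$. By \eqref{eq:many} we get $\delta\ge d^2-\frac12d\ge\frac{10}3d$.
\end{proof}

\section{An inequality for weighted configurations of lines}\label{s:ineq}

We assign a rational number $0<w_L\le1$ to each regular line and put $n:=\sum w_L$. For a crossing $p$ we define
\[
s_p:=\sum_{\tL\ni p}w_L,\qquad q_p:=\sum_{\tL\ni p}w_L^2,\qquad
\kappa_p:=\begin{cases}s_p^2-q_p&\text{if }m_p\le3,\\ 5q_p-s_p^2&\text{if }m_p\ge4 .\end{cases}
\]

\begin{prop}\label{prop:ineq}
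Assume that \eqref{eq:many} holds and that $n\ge n_0$. Then
\[
\frac{8n^2}{5d}\ \le\ 5(d-2)\sum_Lw_L^2+\sum_p\kappa_p .
\]
\end{prop}

\begin{proof}
Put $\varepsilon:=5d/n$, so that $\varepsilon\le2/(3d-5)<\frac12$. Let $Y\to S$ be the blow-up of all crossings. The exceptional curves $E_p$ and the strict transforms $L'$ of the curves $\tL$ form a divisor with simple normal crossings, in which the $L'$ are pairwise disjoint. We endow the pull-back of $\mE$ with the following filtrations.
\begin{itemize}
\item Along $L'$, the subbundle $\lambda_L^2$ has weight $\varepsilon w_L$ and the quotient has weight $0$.
\item If $m_p\le3$, then the squares of the directions of the lines through $p$ are linearly independent in $\mE_p$. We give them the respective weights $\varepsilon w_L$ and complete them to a basis by vectors of weight $0$. This defines a constant filtration of the trivial bundle $\mE|_{E_p}$.
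\item If $m_p\ge4$, let $\Pi_p\subset Q_p$ be the plane spanned by the directions of the lines through $p$. Along $E_p$, the constant rank $3$ subbundle $\Sym^2\Pi_p$ has weight $\varepsilon s_p/3$ and the quotient has weight $0$.
\end{itemize}
All weights are less than one, because $s_p\le m_p\le d$.

We first verify the assumption of Lemma~\ref{lem:BG}. Saturated subsheaves on $Y$ correspond to saturated subsheaves $\mG$ on $S$ of the same degree, and $H\cdot E_p=0$. Let $n(\mG)$ be the sum of the $w_L$ over the lines counted by $N(\mG)$. In the notation of Sect.~\ref{s:sub} we have to show that
\[
n(\mG)\le\frac r6\,n+\frac{\delta}{\varepsilon}.
\]
If $\mK\not\subset\mG$, this follows from $n(\mG)\le N(\mG)$ and Proposition~\ref{prop:sub}~(a). If $\mK\subset\mG$, then the right-hand side is at least $n$ by Proposition~\ref{prop:sub}~(b).

It remains to evaluate \eqref{eq:BG}. We have $c_1(Q)=H$ and $2\ch_2(Q)=-d$, whence
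\[
c_1(\mE)=4H,\qquad 2\ch_2(\mE)=10\ch_2(Q)+c_1(Q)^2=-4d .
\]
Apart from $-4d+4\varepsilon n+\varepsilon^2\sum w_L^2\tL^2$, the left-hand side of \eqref{eq:BG} consists of three terms for each crossing $p$. They come from the drop of the self-intersections of the lines, from $E_p^2=-1$, and from the nodes on $E_p$. After division by $\varepsilon^2$ they add up to
\[
\begin{array}{ll}
-q_p-q_p+2q_p=0&\text{if }m_p\le3,\\[3pt]
-q_p-\frac13s_p^2+\frac23s_p^2=\frac13s_p^2-q_p&\text{if }m_p\ge4 .
\end{array}
\]
In both cases the weights along $E_p$, counted with their ranks, sum to $\varepsilon s_p$. Thus the class on the right-hand side of \eqref{eq:BG} is the pull-back of $4H+\varepsilon\sum w_L\tL$, and that side equals
\[
\tfrac83d+\tfrac43\varepsilon n+\frac{\varepsilon^2}{6}\Bigl(\sum_Lw_L^2\tL^2+\sum_p(s_p^2-q_p)\Bigr).
\]
Altogether \eqref{eq:BG} reads
\[
\tfrac83\varepsilon n-\tfrac{20}3d\ \le\ \frac{\varepsilon^2}{6}\Bigl(-5\sum_Lw_L^2\tL^2+\sum_p\kappa_p\Bigr).
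\]
We insert $\varepsilon=5d/n$ and use \eqref{eq:adj} to complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{s:proof}

Let $N_1$, $N_2$, $N_3$ be the numbers of regular lines with $\mu(L)=1$, $\mu(L)=2$, $\mu(L)\ge3$, respectively, and let $N_s$ be the number of lines in $\sing(X)$. Suppose that
\[
N=N_1+N_2+N_3+N_s>N_0:=\tfrac{25}3d^2-15d .
\]
By \eqref{eq:budget} and Lemma~\ref{lem:24} we have
\begin{equation}\label{eq:excess}
N_2+2N_3+23N_s<d(11d-24)-N_0=\tfrac83d^2-9d .
\end{equation}
In particular $d\ge4$. For a regular line we put
\[
w_L:=1\ \text{ if }\mu(L)\le2,\qquad w_L:=\tfrac12\ \text{ if }\mu(L)\ge3 .
\]
Thus $n=N-x$, where $x:=\frac12N_3+N_s$.

\subsubsection*{The assumptions of Proposition~\ref{prop:ineq}}
For $d=4,5$ the inequality \eqref{eq:excess} forces $N_s=0$. Hence $\Nreg\ge74$, resp.\ $\Nreg\ge134$, and \eqref{eq:many} holds. For $d\ge6$ it gives
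\[
\Nreg>N_0-\tfrac1{23}\bigl(\tfrac83d^2-9d\bigr)=\tfrac1{23}(189d^2-336d)\ge8d^2-\tfrac{27}2d .
\]
Moreover, $4x<\frac83d^2-9d$ by \eqref{eq:excess}, so
\begin{equation}\label{eq:n}
n>N_0-x>\tfrac{23}3d^2-\tfrac{51}4d\ge n_0 .
\end{equation}

\subsubsection*{The contribution of the crossings}
Let $g$ lines of weight $1$ and $b=b_p$ lines of weight $\frac12$ pass through a crossing $p$. We claim that
\begin{equation}\label{eq:kappa}
\kappa_p\le g\cdot\min(m_p-1,2)+\tfrac14b(b-1).
\end{equation}
For $m_p\le3$ this is an equality. For $m_p\ge4$ the right-hand side exceeds $\kappa_p$ by $g(m_p-3)+\frac12b(b-3)$. The second summand is negative only for $b=1,2$. Then it equals $-1$, while $g\ge2$. This proves \eqref{eq:kappa}.

Let $D$ be the sum of the $N_3$ curves $\tL$ of weight $\frac12$. The Hodge index theorem gives $D^2\le N_3^2/d$, so by \eqref{eq:adj} we have
\[
\sum_pb_p(b_p-1)\le N_3^2/d+(d-2)N_3 .
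\]
Summing \eqref{eq:kappa} over all crossings and applying Proposition~\ref{prop:val}, we obtain
\begin{equation}\label{eq:sumkappa}
\sum_p\kappa_p\le(8d-14)N_1+(9d-16)N_2+\tfrac14(d-2)N_3+\frac{N_3^2}{4d}.
\end{equation}

\subsubsection*{Conclusion}
Put $P(t):=\frac{8}{5d}t^2-(13d-24)t$. Since $\sum w_L^2=N_1+N_2+\frac14N_3$ and $n=N_1+N_2+\frac12N_3$, Proposition~\ref{prop:ineq} and \eqref{eq:sumkappa} yield
\[
P(n)\le(d-2)N_2-(5d-9)N_3+\frac{N_3^2}{4d}.
\]
On the other hand, $P$ is increasing for $t\ge n_0$. By \eqref{eq:n},
\[
P(n)>P(N_0-x)=\frac d3N_0-\Bigl(\frac{41}3d-24\Bigr)x+\frac{8x^2}{5d}.
\]
As $\frac85x^2\ge\frac14N_3^2$, the two inequalities combine to
\begin{align*}
\tfrac13dN_0&<(d-2)N_2+\bigl(\tfrac{11}6d-3\bigr)N_3+\bigl(\tfrac{41}3d-24\bigr)N_s\\
&\le d\,(N_2+2N_3+23N_s).
\end{align*}
By \eqref{eq:excess} this implies $\frac{25}9d^2-5d<\frac83d^2-9d$, which is absurd. Theorem~\ref{thm} is proved. \qed

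\begin{rem}
Suppose that $d\ge12$ and that all lines on $X$ are regular and of the first kind. Then the proof of Proposition~\ref{prop:val} gives $v(L)\le8d-14$ for every line. Taking all $w_L=1$ in Proposition~\ref{prop:ineq} and \eqref{eq:kappa}, one obtains the stronger bound $N\le\frac58d(13d-24)$.
\end{rem}

\end{document}
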